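\documentclass[10pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{rem}{Remark}
\newcommand{\E}{{\mathbb E}}
\renewcommand{\P}{{\mathbb P}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Sph}{{\mathbb S}^{d-1}}
\DeclareMathOperator{\vol}{vol}

\title{Random Steiner symmetrizations and the moment of inertia}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Coupier and Davydov proved that Steiner symmetrizations in independent random directions, with densities bounded by a constant $\alpha<\frac{d}{d-1}$, drive a convex body of $\R^d$ to a ball almost surely at rate $e^{-c\sqrt n}$. We give a short and elementary proof of this theorem. It rests on an exact formula for the mean moment of inertia of a Steiner symmetral, and under the same hypothesis it yields the better rate $e^{-cn}$.
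\end{abstract}

\section{Introduction}

Take a convex body $A$ of $\R^d$, $d\geq2$, and a unit vector $u$. If every chord of $A$ parallel to $u$ is moved along its own line until its midpoint lies in $u^\perp$, one obtains the \textit{Steiner symmetral} $S_uA$. Averaging $A$ with its mirror image in $u^\perp$ gives instead the \textit{Minkowski symmetral} $B_uA$. Repeated in suitable directions, either operation brings $A$ close to a ball. We are interested in how fast this happens when the directions are random.

For well chosen directions, the reference result is due to Klartag \cite{K}: $O(d^4\log^2(1/\varepsilon))$ Steiner symmetrizations suffice to come within Hausdorff distance $\varepsilon$ of the ball. He first treats Minkowski symmetrizations by spherical harmonics, and then uses the inclusion $S_uA\subset B_uA$. Florentin and Segal \cite{FS} gave a direct argument based on the surface area, with a bound polynomial in $1/\varepsilon$.

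For uniform random directions, almost sure convergence goes back to Mani-Levitska \cite{ML}; a recent generalization is due to Kipp and Sagmeister \cite{KS}. Vol\v{c}i\v{c} \cite{V} dealt with measurable sets by following their moment of inertia. Burchard and Fortier \cite{BF} obtained power rates by bounding the expected drop of a similar functional. The closest work to ours is that of Coupier and Davydov \cite{CD}. Building on Klartag's method, they proved almost sure convergence at rate $e^{-c\sqrt n}$ for independent directions whose densities are bounded by some $\alpha<\frac d{d-1}$. Their proof combines the exponential rate for Minkowski symmetrizations, an inequality of Bokowski and Heil on quermassintegrals, and an induction over blocks of directions of growing length. Both \cite{BF} and \cite{CD} ask whether the true rate is exponential.

Our main result (Theorem \ref{thm:Steiner}) contains the theorem of Coupier and Davydov and answers this question positively. The proof needs neither Minkowski symmetrizations, nor spherical harmonics, nor quermassintegrals, nor blocks. Like Vol\v{c}i\v{c}, we follow the moment of inertia $I(K)=\int_K\|x\|^2dx$. The point is that its mean after one symmetrization in a uniform direction $U$ can be computed exactly:
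\begin{equation}\label{identity}
\E\, I(S_UK)=\frac{d-1}{d}\,I(K)+\frac{1}{2d\kappa_d}\int_K\int_K\frac{dx\,dz}{\|x-z\|^{d-2}}\,,
\end{equation}
where $\kappa_d$ is the volume of the unit ball. At fixed volume, the last term is largest for the ball. So the excess of $I$ over its value at the ball shrinks in mean by the factor $\frac{d-1}d$ at each step.

The ingredients are classical. The computation leading to (\ref{identity}) is the integral-geometric one that turns chord power integrals into double integrals over the body (see \cite{SW}). The extremal property of the ball goes back to Carleman \cite{C} and is a case of the Riesz rearrangement inequality; we include its usual proof. To our knowledge, their combination into a contraction for Steiner symmetrization is new.

Section \ref{sect:Def} fixes the notation. Theorem \ref{thm:Steiner} is proved in Section \ref{sect:Steiner}, with an elementary comparison of distances given in Appendix \ref{appendix}. Section \ref{sect:Mink}, which is not used for the main result, shortens the proof of the companion theorem of \cite{CD} on Minkowski symmetrizations. Two questions are raised in Section \ref{sect:Open}.

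\section{Steiner and Minkowski symmetrizations}
\label{sect:Def}

A \textit{convex body} is a compact convex set with nonempty interior. We write $D$ for the closed unit ball, $\sigma$ for the uniform probability measure on $\Sph$, and $R(K)=\max_{x\in K}\|x\|$. The Hausdorff distance $d_H$ and the Nikod\'ym distance $d_N(K,K')=\vol(K\triangle K')$ define the same topology on convex bodies.

Let $K$ be a convex body and $u\in\Sph$. For $y\in u^\perp$, the set $K_y=\{t\in\R:\ y+tu\in K\}$ is an interval, whose length we denote by $\ell(y)$. Then
$$
S_uK=\{y+tu:\ y\in u^\perp,\ K_y\neq\emptyset,\ |t|\leq\ell(y)/2\}.
$$
This is a convex body, symmetric about $u^\perp$, with $\vol(S_uK)=\vol(K)$ and $R(S_uK)\leq R(K)$. Moreover $S_uD=D$.

Let $\pi_u(x)=x-2\langle x,u\rangle u$ and $B_uK=\frac12(K+\pi_uK)$. In terms of the support function $f_K(\theta)=\max_{x\in K}\langle x,\theta\rangle$, we have $f_{B_uK}=\frac12(f_K+f_K\circ\pi_u)$. Thus $B_u$ preserves the mean radius $L(K)=\int f_K\,d\sigma$ and does not increase $R(K)$. Also $d_H(K,K')=\|f_K-f_{K'}\|_\infty$. All these facts can be found in \cite{G,S}.

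Throughout, $(U_k)_{k\geq1}$ are independent random directions whose laws $\nu_k$ have densities with respect to $\sigma$ satisfying
\begin{equation}\label{hypo}
\frac{d\nu_k}{d\sigma}\leq\alpha<\frac d{d-1}\qquad\sigma\mbox{-a.e., for all }k .
\end{equation}
We set
$$
q=\alpha\,\frac{d-1}d<1,\qquad S_nA=S_{U_n}\cdots S_{U_1}A,\qquad B_nA=B_{U_n}\cdots B_{U_1}A .
$$

\section{Random Steiner symmetrizations}
\label{sect:Steiner}

\subsection{Rate of convergence}

\begin{thm}\label{thm:Steiner}
Assume (\ref{hypo}). Let $A$ be a convex body of volume $\kappa_d$, and put $R=R(A)$ and $C=dR^2(2R)^{2d}$. Then, for every $n$,
\begin{equation}\label{moment}
\E\,d_H(S_nA,D)^{2d}\leq Cq^n .
\end{equation}
Let $c>0$ be such that $\beta:=qe^{2dc}<1$. Almost surely, there is a smallest integer $n_0\geq1$ such that
\begin{equation}\label{rate}
d_H(S_nA,D)\leq e^{-cn}\quad\mbox{for all }n\geq n_0 ,
\end{equation}
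and, for every $m\geq1$,
\begin{equation}\label{tail}
\P(n_0>m)\leq\frac{C}{1-\beta}\,\beta^m .
\end{equation}
\end{thm}

\begin{rem}
Under the same hypotheses, Theorem 3 of \cite{CD} states that $d_H(S_nA,D)\leq c_1e^{-c_2\sqrt n}$ from some random index on, and that this index exceeds $m$ with probability at most $c_1e^{-c_2\sqrt m}$. Both assertions follow from (\ref{rate}) and (\ref{tail}), with $c_1=\max\{1,C/(1-\beta)\}$ and $c_2=\min\{c,-\log\beta\}$. Other volumes are reached by scaling.
\end{rem}

\begin{rem}
The proof only uses that the conditional law of $U_n$ given $U_1,\dots,U_{n-1}$ satisfies (\ref{hypo}). It therefore also covers the Markov chains of directions considered in \cite{CD}.
\end{rem}

\begin{rem}
The exponential order cannot be improved. If $A=D+a_0$ with $a_0\neq0$, then $S_nA=D+a_n$, where $a_n$ is the projection of $a_{n-1}$ onto $U_n^\perp$. For uniform directions the ratios $\|a_n\|/\|a_{n-1}\|$ are i.i.d.\ with integrable logarithm, so $\frac1n\log d_H(S_nA,D)$ has a finite limit almost surely.
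\end{rem}

\begin{rem}\label{rem:dim}
For uniform directions, $q\leq e^{-1/d}$. By (\ref{moment}), distance $\varepsilon$ is reached by some sequence of $n$ directions as soon as $n\geq2d^2\log(2R/\varepsilon)+d\log(dR^2)$. Klartag and Milman \cite{KM} showed that $3d$ Steiner symmetrizations can make $R$ smaller than a universal constant. Hence $O(d^2\log(1/\varepsilon))$ symmetrizations suffice for $\varepsilon<\frac12$, to be compared with $O(d^4\log^2(1/\varepsilon))$ in \cite{K}.
\end{rem}

For a convex body $K$ of volume $\kappa_d$, define the \textit{excess of inertia}
$$
J(K)=I(K)-I(D).
$$
It controls the distance to the ball, and in particular it is nonnegative. This is the content of the next lemma, proved in Appendix \ref{appendix}.

\begin{lem}\label{lem:dist}
If $K\subset RD$ is a convex body of volume $\kappa_d$, then
$$
\left(\frac{d_H(K,D)}{2R}\right)^{2d}\leq\left(\frac{d_N(K,D)}{2\kappa_d}\right)^2\leq\frac{d}{\kappa_d}\,J(K).
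$$
\end{lem}

The key step is the following contraction property.

\begin{prop}\label{prop:contraction}
If $K$ is a convex body of volume $\kappa_d$ and $U$ has law $\sigma$, then
$$
\E\,J(S_UK)\leq\frac{d-1}d\,J(K).
$$
\end{prop}

\begin{proof}[Proof of Theorem \ref{thm:Steiner}]
Since $J\geq0$, hypothesis (\ref{hypo}) and Proposition \ref{prop:contraction} give
$$
\E\big[J(S_nA)\mid U_1,\dots,U_{n-1}\big]\leq\alpha\int_{\Sph}J(S_uS_{n-1}A)\,d\sigma(u)\leq q\,J(S_{n-1}A).
$$
Hence $\E J(S_nA)\leq q^nJ(A)\leq q^n\kappa_dR^2$. As $S_nA\subset RD$, Lemma \ref{lem:dist} yields (\ref{moment}). By Markov's inequality, $\P(d_H(S_nA,D)>e^{-cn})\leq C\beta^n$. Summing over $n\geq m$ gives (\ref{tail}), with $n_0=\infty$ if (\ref{rate}) holds for no integer. Letting $m\to\infty$ shows that $n_0$ is almost surely finite.
\end{proof}

\subsection{Proof of Proposition \ref{prop:contraction}}

Set $W(K)=\int_K\int_K\|x-z\|^{2-d}\,dx\,dz$. We first establish (\ref{identity}). Fix $u\in\Sph$. For each $y\in u^\perp$,
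\begin{equation}\label{chord}
\int_{-\ell(y)/2}^{\ell(y)/2}t^2\,dt=\frac{\ell(y)^3}{12}=\frac14\int_{K_y}\int_{K_y}|s-t|\,ds\,dt .
\end{equation}
Split $\|y+tu\|^2=\|y\|^2+t^2$. The integral of $\|y\|^2$ is the same over $S_uK$ as over $K$. For the integral of $t^2$, use (\ref{chord}) and put $x=y+tu$, $r=s-t$. This gives
$$
I(S_uK)=\int_K\big(\|x\|^2-\langle x,u\rangle^2\big)\,dx+\frac14\int_K\int_\R\mathbf 1_K(x+ru)\,|r|\,dr\,dx .
$$
Now average over $u$. We have $\int\langle x,u\rangle^2d\sigma(u)=\|x\|^2/d$ and, in polar coordinates centered at $x$,
$$
\int_{\Sph}\int_\R\mathbf 1_K(x+ru)\,|r|\,dr\,d\sigma(u)=\frac2{d\kappa_d}\int_K\|x-z\|^{2-d}\,dz .
$$
This proves (\ref{identity}). Subtracting from it the same identity for $D=S_UD$, we get
\begin{equation}\label{exact}
\E\,J(S_UK)=\frac{d-1}d\,J(K)-\frac{W(D)-W(K)}{2d\kappa_d}\,.
\end{equation}
In the plane, $W(K)=\vol(K)^2=W(D)$ and we are done. For $d\geq3$, the proposition follows from (\ref{exact}) and the classical inequality below.

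\begin{lem}\label{lem:Riesz}
If $K$ is a convex body of volume $\kappa_d$, then $W(K)\leq W(D)$.
\end{lem}

\begin{proof}
First, $W(S_uK)\geq W(K)$ for every $u$. Indeed, the chords above $y,y'\in u^\perp$ contribute to $W(K)$ the amount
$$
\int_\R\big(\|y-y'\|^2+\tau^2\big)^{1-d/2}\ \mathrm{length}\big(K_y\cap(K_{y'}+\tau)\big)\,d\tau .
$$
The superlevel sets of the first factor are intervals centered at $0$. The second factor is a trapezoidal function of $\tau$, and symmetrization translates it so that its superlevel sets become centered at $0$ too. Two intervals of given lengths overlap most when they are concentric, so by the layer-cake formula the contribution does not decrease.

Next, let $R=R(K)$. By Blaschke's selection theorem, the convex bodies of volume $\kappa_d$ contained in $RD$ form a compact family. It is stable under every $S_u$. The functionals $I$ and $W$ are Lipschitz on it for $d_N$, since $\|z\|^{2-d}$ is locally integrable. Among the maximizers of $W$ in this family, choose one, $M$, with least $I$. For every $u$, the body $S_uM$ is again a maximizer, so
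$$
0\geq I(M)-I(S_uM)=\int_{u^\perp}\ell(y)\,b(y)^2\,dy ,
$$
where $\ell(y)$ and $b(y)$ are the length and midpoint of $M_y$. Thus almost every chord is already centered, and $M=S_uM$. Being symmetric about every hyperplane through the origin, $M$ is a centered ball. So $M=D$.
\end{proof}

\begin{rem}
Convexity can be dropped if $d_N$ is used in place of $d_H$. Let $K$ be a Borel set of volume $\kappa_d$ with $I(K)<\infty$. The map $t\mapsto\mathrm{length}(K_y\cap(-\infty,t])$ is $1$-Lipschitz and carries Lebesgue measure on $K_y$ to Lebesgue measure on $[0,\ell(y)]$. So the last equality in (\ref{chord}) becomes ``$\leq$'', and so does (\ref{exact}). The bound $W(K)\leq W(D)$ holds for all such sets by the Riesz rearrangement inequality \cite[Theorem 3.7]{LL}, and the second inequality of Lemma \ref{lem:dist} does not use convexity. Therefore
$$
\E\,d_N(S_nK,D)^2\leq4d\kappa_d\,J(K)\,q^n .
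$$
\end{rem}

\section{Random Minkowski symmetrizations}
\label{sect:Mink}

The next statement is essentially Theorem 2 of \cite{CD}. We keep the strategy of \cite{K,CD}, but replace their dimension counts by the evaluation of one polynomial at one point.

\begin{thm}\label{thm:Mink}
Assume (\ref{hypo}) and let $A$ be a convex body. Then (\ref{moment}), (\ref{rate}) and (\ref{tail}) hold for $d_H(B_nA,L(A)D)$ in place of $d_H(S_nA,D)$, with a constant $C$ depending only on $d$ and $R=R(A)$.
\end{thm}

\begin{proof}
Recall that the complex space $L^2(\sigma)$ is the orthogonal sum of the spaces $\mathcal S_k$, $k\geq0$, of spherical harmonics of degree $k$, and that each $\mathcal S_k$ is invariant and irreducible under the orthogonal group \cite{AH}. The operator $P_uh=\frac12(h+h\circ\pi_u)$ is an orthogonal projection preserving each $\mathcal S_k$. If $U$ has law $\sigma$, then $\E P_U$ commutes with the orthogonal group. By Schur's lemma it acts on $\mathcal S_k$ as a scalar $\lambda_k$.

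Test this on $g(x)=(x_1+ix_2)^k$ at the point $e_1$. Write $\langle U,e_1\rangle+i\langle U,e_2\rangle=\rho e^{i\varphi}$, so that $\varphi$ is uniform and independent of $\rho$, and $\E\rho^2=2/d$. Then $g(e_1)=1$ and $g(\pi_Ue_1)=(1-\rho^2-\rho^2e^{2i\varphi})^k$. Averaging first over $\varphi$, we find for $k\geq1$
$$
\lambda_k=\frac{1+\E(1-\rho^2)^k}2\leq\frac{1+\E(1-\rho^2)}2=\frac{d-1}d\,.
$$
Hence $\E\|P_Uh\|_2^2=\langle h,(\E P_U)h\rangle\leq\frac{d-1}d\|h\|_2^2$ whenever $h$ has mean zero. The functions $h_n=f_{B_nA}-L(A)$ have mean zero and satisfy $h_n=P_{U_n}h_{n-1}$. Conditioning as before gives $\E\|h_n\|_2^2\leq q^n\|h_0\|_2^2\leq q^nR^2$.

Let $\varepsilon=\|h_n\|_\infty=d_H(B_nA,L(A)D)$ and $t=\varepsilon/(2R)\leq1$. As $h_n$ is $R$-Lipschitz, $|h_n|\geq Rt$ on a cap of Euclidean radius $t$. This cap has measure at least $c_dt^{d-1}$, with $c_d>0$ depending only on $d$. So $\|h_n\|_2^2\geq c_dR^2t^{d+1}\geq c_dR^2t^{2d}$. This gives (\ref{moment}), and the rest follows as in Theorem \ref{thm:Steiner}.
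\end{proof}

\section{Open questions}
\label{sect:Open}

The threshold $\frac d{d-1}$ in (\ref{hypo}) is simply the inverse of the contraction factor. Is the convergence of $S_nA$ still exponential for every finite $\alpha$?

The number of Steiner symmetrizations needed to approach the ball is conjectured to be linear in the dimension (see \cite{FS}). One of the two factors $d$ in Remark \ref{rem:dim} comes from the exponent in Lemma \ref{lem:dist}. Can it be removed?

\appendix
\section{Appendix: distances to the ball}
\label{appendix}

\begin{proof}[Proof of Lemma \ref{lem:dist}]
Since $K$ and $D$ have equal volumes, $R\geq1$ and
$$
v:=\vol(K\setminus D)=\vol(D\setminus K)=\tfrac12d_N(K,D).
$$

For the first inequality, assume $\varepsilon=d_H(K,D)>0$ and put $t=\varepsilon/(2R)\leq1$. One of the two bodies, say $P$, contains a point $a$ at distance $\varepsilon$ from the other one, $Q$. The set $a+t(\mathrm{int}\,P-a)$ lies in $P$ by convexity. Its points are at distance less than $2Rt=\varepsilon$ from $a$, so it misses $Q$. Hence $v\geq t^d\kappa_d$.

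For the second inequality, the equality of volumes gives
$$
J(K)=\int_{K\setminus D}(\|x\|^2-1)\,dx+\int_{D\setminus K}(1-\|x\|^2)\,dx\geq\int_{D\setminus K}(1-\|x\|^2)\,dx .
$$
For $0\leq s\leq1$, the shell $\{x\in D:\ 1-\|x\|^2\leq s\}$ has volume $\kappa_d(1-(1-s)^{d/2})\leq d\kappa_ds/2$. Since $2v/(d\kappa_d)\leq1$, the layer-cake formula yields
\[
J(K)\geq\int_0^{2v/(d\kappa_d)}\Big(v-\frac{d\kappa_d}2\,s\Big)\,ds=\frac{v^2}{d\kappa_d}\,.\qedhere
\]
\end{proof}

{\small
\begin{thebibliography}{99}
\bibitem{AH} K. Atkinson and W. Han. \textit{Spherical Harmonics and Approximations on the Unit Sphere: An Introduction}. Lecture Notes in Math. 2044, Springer, 2012.
\bibitem{BF} A. Burchard and M. Fortier. Random polarizations. \textit{Adv. Math.} 234 (2013), 550--573.
\bibitem{C} T. Carleman. \"Uber eine isoperimetrische Aufgabe und ihre physikalischen Anwendungen. \textit{Math. Z.} 3 (1919), 1--7.
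\bibitem{CD} D. Coupier and Yu. Davydov. Random symmetrizations of convex bodies. \textit{Adv. in Appl. Probab.} 46 (2014), 603--621. Theorem numbers refer to arXiv:1211.1785.
\bibitem{FS} D. I. Florentin and A. Segal. Stability and rate of convergence of the Steiner symmetrization. arXiv:1505.03550, 2015.
\bibitem{G} P. M. Gruber. \textit{Convex and Discrete Geometry}. Springer, 2007.
\bibitem{KS} C. Kipp and \'A. Sagmeister. Random convergence of generalized Steiner processes. arXiv:2610.05113, 2026.
\bibitem{K} B. Klartag. Rate of convergence of geometric symmetrizations. \textit{Geom. Funct. Anal.} 14 (2004), 1322--1338.
\bibitem{KM} B. Klartag and V. D. Milman. Isomorphic Steiner symmetrization. \textit{Invent. Math.} 153 (2003), 463--485.
\bibitem{LL} E. H. Lieb and M. Loss. \textit{Analysis}, 2nd edition. Amer. Math. Soc., 2001.
\bibitem{ML} P. Mani-Levitska. Random Steiner symmetrizations. \textit{Studia Sci. Math. Hungar.} 21 (1986), 373--378.
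\bibitem{S} R. Schneider. \textit{Convex Bodies: The Brunn--Minkowski Theory}, 2nd edition. Cambridge University Press, 2014.
\bibitem{SW} R. Schneider and W. Weil. \textit{Stochastic and Integral Geometry}. Springer, 2008.
\bibitem{V} A. Vol\v{c}i\v{c}. Random Steiner symmetrizations of sets and functions. \textit{Calc. Var. Partial Differential Equations} 46 (2013), 555--569. See also arXiv:0902.0462.
\end{thebibliography}}

\end{document}
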